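\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\Ade}{\mathbb A}
\newcommand{\Gbf}{\mathbf G}
\newcommand{\Hbf}{\mathbf H}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Mbf}{\mathbf M}
\newcommand{\Nbf}{\mathbf N}
\newcommand{\Qbf}{\mathbf Q}
\newcommand{\Rbf}{\mathbf R}
\newcommand{\Sbf}{\mathbf S}
\newcommand{\Tbf}{\mathbf T}
\newcommand{\Ubf}{\mathbf U}
\newcommand{\Abf}{\mathbf A}
\newcommand{\Oscr}{\mathscr O}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\hfr}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
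\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title[Convergence of orbital integrals]{Convergence of orbital integrals on reductive groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary connected reductive group over a non-archimedean local field of any characteristic, we show that all centralisers are unimodular and that all orbital integrals converge absolutely.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G=\Gbf(F)$, where $\Gbf$ is a connected reductive group over a non-archimedean local field $F$. The definition of the \emph{orbital integral} at $\gamma\in G$ rests on two facts. The centraliser $G_\gamma$ must be unimodular, so that the conjugacy class carries an invariant measure, and this measure must be finite on compact subsets of $G$. In characteristic $0$ both facts are classical, the second being the theorem of Deligne and Ranga~Rao \cite{Rao}.

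In characteristic $p>0$ the classical argument breaks down. Jordan decompositions need not be rational, centralisers need not be smooth, and one geometric class may contain uncountably many rational classes. McNinch \cite{McN} proved convergence for unipotent elements under mild restrictions on $p$, and for all elements when $p-1$ exceeds the semisimple rank. Lemaire \cite{Lem} constructed an invariant Radon measure on each rational unipotent stratum, for any $p$. He deduced convergence for a class that is open in its stratum, and more generally for a class in such a stratum under two hypotheses: that the centraliser is unimodular, and that a suitable slice exists.

Results covering all elements and all $p$ have been confined to type A. Inner forms of $\GL_n$ were treated by Deligne--Kazhdan--Vign\'eras \cite{DKV}, following Howe \cite{Howe}; see also \cite[\S4.8]{Lau}. Unitary groups were treated recently by Kim and Park \cite{KP}, who expect their method to extend to the other classical groups for $p\ne2$. We remove all restrictions on the group, the element and the characteristic.

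\begin{thm*}[Theorem~\ref{th:main}]
Let $\Gbf$ be any connected reductive group over any non-archimedean local field $F$, and let $\gamma\in G$. Then $G_\gamma$ is unimodular, and $O^G_\gamma(f)$ converges absolutely for every $f\in C_c^\infty(G)$.
\end{thm*}

The earlier proofs attach a parabolic subgroup to $\gamma$ and describe the orbit of $\gamma$ under it. We use no such description, and start instead from a global observation. If $\gamma$ is defined over a global field, its local orbital integral is dominated by an integral of the kernel of the trace formula. Reduction theory bounds this integral, and it gives a power saving for the part of the class close to the boundary. Counting arguments of a similar kind are used for the geometric side of the trace formula in \cite{CL,FL}.

This handles only countably many classes, and the main difficulty is to reach the others. With resolution of singularities one could try to detect divergence on a divisor and then specialise. In its absence little is known about such integrals (compare \cite{GH}). Our substitute is as follows. A set of large volume gives rise to a valued field with a large lattice of bounded derivations; this is the lattice underlying Temkin's K\"ahler seminorm \cite{Tem}. We deduce from a theorem of Gabber and Ramero \cite{GR} that such derivations can always be integrated, which yields a large polydisc. A truncated polydisc is a finite amount of algebraic data. It can therefore be specialised to a global field, where it violates the global estimate.

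\subsection*{Outline of the paper}
We recall some facts on imperfect fields in \S\ref{sec:review}. In \S\ref{sec:classes} we construct a function that measures the distance to the boundary of a class, and in \S\ref{sec:main} we reduce convergence to a decay estimate for its level sets. The global estimate is proved in \S\ref{sec:global}, and the construction of polydiscs occupies \S\ref{sec:derivations}. The two are combined in \S\ref{sec:proof}.

\subsection*{Notation and preliminaries}
As the theorem is known in characteristic $0$, we take $F=\FF_q((t))$, with valuation ring $\Oscr$. On any local field, $\val$ is the normalised valuation and $|\cdot|$ the normalised absolute value. For a tuple or matrix $x$ we put $|x|=\max_i|x_i|$ and $\|x\|=\max(1,|x|)$. A separable closure of $E$ is denoted by $E^s$. Algebraic groups are written in boldface, and we fix an embedding $\Gbf\subset\SL_N$.

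A group scheme of finite type over a field has a \emph{largest smooth subgroup}, which has the same points in every separable extension \cite[Lemma~C.4.1]{CGP}. We write $\Hbf$ for the largest smooth subgroup of the centraliser of $\gamma$, so that $H=\Hbf(F)=G_\gamma$, and we put $\hfr=\Lie\Hbf$. The $G$-conjugacy class of $\gamma$ is denoted by $\Ocal_G(\gamma)$.

\section{Review of imperfect fields}\label{sec:review}

\begin{defn}
A \emph{$t$-field} is an extension $E$ of $\FF_p(t)$ with $[E:E^p]=p$ and $t\notin E^p$.
\end{defn}

Examples are $F$, the finite separable extensions of $\FF_p(t)$, and their completions. Every extension of $t$-fields is separable. An element of a $t$-field can be written uniquely as
\begin{equation}\label{eq:lambda}
x=\sum_{0\le i<p^e}\lambda_{e,i}(x)^{p^e}t^i .
\end{equation}
We write $\lambda_e(x)$ for the tuple of components, and apply $\lambda_e$ to tuples entry by entry. A \emph{$\lambda$-polynomial of level $e$} is a polynomial in $\lambda_e(x)$. It is also a $\lambda$-polynomial of each higher level.

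Substituting \eqref{eq:lambda} in the equations of an affine $E$-variety $Y$ gives its \emph{prolongation} $Y^{[e]}$. The map $\lambda_e$ identifies $Y(E')$ with $Y^{[e]}(E')$ for each $t$-field $E'\supset E$. Up to a Frobenius twist, $Y^{[e]}$ is a Weil restriction. So prolongation preserves group structures and linear actions, and it takes smooth connected groups to smooth connected groups \cite[\S A.5]{CGP}.

The Hasse derivatives $D_i$ with respect to $t$ are $\lambda$-polynomials. Suppose that $\Phi$ is a homomorphism from a $t$-field to a power series ring over an extension field, that $\Phi(x)$ has constant term $x$, and that $\Phi(t)=t+\sigma$. Applying $\Phi$ to \eqref{eq:lambda} and letting $e\to\infty$ gives
\begin{equation}\label{eq:taylor}
\Phi(x)=\sum_{i\ge0}D_i(x)\sigma^i .
\end{equation}

For an element of a global function field, the height $\hgt$ is the degree of the polar divisor.

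\begin{lem}\label{lem:lambda}
There are constants $C_e$, depending only on $p$ and $e$, with the following properties.
\begin{enumerate}
\item Let $E$ be a local $t$-field with uniformiser $u$, and put $c(E)=\max(0,\val(dt/du))+\max(0,-\val t)$. Then
\[\val\lambda_{e,i}(x)\ge p^{-e}\val x-C_e(1+c(E)).\]
If $c(E)=0$, then $\lambda_e$ preserves integrality.
\item In a global $t$-field of genus $g$ we have $\hgt\lambda_{e,i}(x)\le C_e(\hgt x+g+\hgt t)$.
\end{enumerate}
\end{lem}
\begin{proof}
By iteration we may take $e=1$. Then $\lambda_{1,i}(x)^p$ is an $\FF_p[t]$-linear combination of $x,\partial x,\dots,\partial^{p-1}x$, where $\partial=(dt/du)^{-1}d/du$. This gives (1). For (2), sum over the places, noting that the divisor of zeros of $dt$ has degree at most $2g-2+2\hgt t$.
\end{proof}

We use the following theorems of model theory.

\begin{prop}\label{prop:model}
\begin{enumerate}
\item \cite{Ers,Del} Every inclusion of separably closed $t$-fields is elementary, and their theory eliminates quantifiers once the $\lambda_{e,i}$ are added to the language. In particular, a first-order property of a finite tuple in $F^s$, formulated in the language of rings with the constant $t$, also holds for some tuple in $\FF_p(t)^s$.
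\item \cite{Rob} The theory of algebraically closed non-trivially valued fields eliminates quantifiers: every formula is equivalent to a Boolean combination of inequalities $v(f_1)\le v(f_2)$, where $f_1,f_2$ are polynomials.
\end{enumerate}
\end{prop}

By (1) and Galois theory, an element definable over a tuple $x$ and a $t$-field $E$ lies in $E(\lambda_e(x))$ for some $e$. By compactness, a function definable over $E$ is therefore given, on each of finitely many definable pieces, by quotients of $\lambda$-polynomials over $E$.

\section{Centralisers and conjugacy classes}\label{sec:classes}

The aim of this section is Proposition~\ref{prop:lifts}. Let $F^*$ be an ultrapower of $F$, and let $V$ be a valuation ring of $F^*$ containing both $F$ and the ultrapower $\Oscr^*$. Then $V$ is henselian and stable under the $\lambda_{e,i}$. Since $\val(t-z^p)\le1$ for all $z\in F$, the element $t$ is not a $p$-th power in the residue field $\kappa$ of $V$. Hence $\kappa/F$ is separable. It follows that
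\begin{equation}\label{eq:lift}
Z(V)\to Z(\kappa)\text{ is surjective for every $F$-scheme $Z$ of finite type.}
\end{equation}
Indeed, the Zariski closure of a $\kappa$-point is smooth at that point, so Hensel's lemma applies.

\begin{lem}\label{lem:inverse}
Let a smooth connected affine $F$-group $\Mbf$ act linearly on the right on a vector space $W$. Let $w\in W(F)$, and let $\Mbf'$ be the largest smooth subgroup of its stabiliser. There is a finite tuple $\Pcal$ of $\lambda$-polynomials on $W$ such that:
\begin{enumerate}
\item $\Pcal(w)\ne0$, and $\Pcal(xm)=c(m)\Pcal(x)$ for a matrix $c$ of $\lambda$-polynomials on $\Mbf$;
\item if $m\in\Mbf(F^*)$, $wm\in W(V)$, and some entry of $\Pcal(wm)$ is a unit of $V$, then $\Mbf'm\in(\Mbf'\backslash\Mbf)(V)$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $wm\mapsto\Mbf'm$ on the orbit $w\Mbf(F^s)$ is definable over $F$. Fix a dense affine open $Y_0\subset\Mbf'\backslash\Mbf$. Apply \S\ref{sec:review} to describe, by finitely many $\lambda$-polynomials, the locus mapping into $Y_0$ and the coordinates of the map on it. Let $\Pcal_0$ be the product of those $\lambda$-polynomials in this description which do not vanish identically on the orbit. As $\Mbf^{[e]}$ is irreducible, $\Pcal_0$ does not vanish identically on the orbit.

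The part of the orbit where $\Pcal_0\ne0$ lies in a single piece. On it, $\Mbf'm$ lies in $Y_0$, and its coordinates are $\lambda$-polynomials in $wm$ divided by $\Pcal_0(wm)$. This remains true over $F^*$ by Proposition~\ref{prop:model}(1).

The translates of $\Pcal_0$ under $\Mbf^{[e]}$ span a finite-dimensional space. Since $\Mbf(F)$ is Zariski dense in $\Mbf^{[e]}$, this space has a basis $\Pcal$ consisting of functions $x\mapsto\Pcal_0(xm_i)$ with $m_i\in\Mbf(F)$. Then (1) holds. If $\Pcal_0(wmm_i)$ is a unit, then $\Mbf'mm_i\in Y_0(V)$, which gives (2).
\end{proof}

The next lemma says that certain generically trivial torsors are trivial. For the corresponding results over Laurent series and over regular local rings, see \cite{FG,BCS}.

\begin{lem}\label{lem:torsor}
Let $\Hbf\subset\GL_N$ be any smooth closed $F$-subgroup. If $g\in\GL_N(F^*)$ and $\Hbf g\in(\Hbf\backslash\GL_N)(V)$, then $g\in\Hbf(F^*)\GL_N(V)$.
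\end{lem}
\begin{proof}
By Chevalley's theorem, $\Hbf$ is the stabiliser of a line in a representation $W$. Let $\Gbf_1=\GL_N\times\GG_m$ act on $W$, the second factor acting by scalars, and let $w$ span the line. The orbit $X$ of $w$ is a $\GG_m$-torsor over $\Hbf\backslash\GL_N$, and the stabiliser of $w$ is isomorphic to $\Hbf$. It thus suffices to show that every $x\in X(V)\cap w\Gbf_1(F^*)$ lies in $w\Gbf_1(V)$. Let $\Bbf$ be the standard Borel subgroup of $\Gbf_1$.

\emph{Reduction to $\Bbf$.} Consider finite-dimensional $\Bbf$-stable spaces of $\lambda$-polynomials on $W$. By the Iwasawa decomposition, a family of such spaces has a common zero in $w\Gbf_1(F)$ if and only if it has one in the compact set $w\Gbf_1(\Oscr)$. By Zorn's lemma there is a maximal family with a common zero $w_1\in w\Gbf_1(F)$. Apply Lemma~\ref{lem:inverse} to $(\Bbf,w_1)$, obtaining a tuple $\Pcal_1$ and a smooth subgroup $\Sbf\subset\Bbf$. As $\Pcal_1(w_1)\ne0$, maximality and compactness give a finite sum $I$ of members of the family such that $I$ and $\Pcal_1$ have no common zero in $w\Gbf_1(F)$. They then have none in $w\Gbf_1(F^*)$.

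After translating $x$ by $\Gbf_1(\Oscr^*)$, we may write $x=w_1\beta$ with $\beta\in\Bbf(F^*)$. Then $I(x)=0$. Suppose that $\Pcal_1(x)$ reduces to zero in $\kappa$. Apply \eqref{eq:lift} to the subscheme of the prolongation of $\overline X$ defined by $I$ and $\Pcal_1$. We obtain $x'\in X(V)$ with the same reduction as $x$ and with $I(x')=\Pcal_1(x')=0$. The orbit maps of $X$ are smooth, so $x'\in x\Gbf_1(V)$ by Hensel's lemma. This contradicts the choice of $I$. Therefore $\Sbf\beta\in(\Sbf\backslash\Bbf)(V)$, by Lemma~\ref{lem:inverse}(2).

\emph{The solvable case.} The group $\Sbf^0$ is trigonalisable, so it is the semidirect product of a split torus and a smooth connected unipotent group \cite[15.4]{Bor}. Let $\Rbf$ be generated by the torus and the maximal split unipotent subgroup. Tori act trivially on wound unipotent groups \cite[\S B.4]{CGP}. Hence $\Rbf$ is normal in $\Sbf$, and $\Abf=\Sbf/\Rbf$ has wound unipotent identity component.

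Let $V'$ be the strict henselisation of $V$, with fraction field $F'$. We claim that $\Abf(F')=\Abf(V')$. Smooth surjections are surjective on $V'$-points, and the claim is clear for finite \'etale groups. By \cite[\S\S B.1, B.3]{CGP} we may therefore assume that $\Abf$ is the zero locus of an additive polynomial whose principal part $\sum c_ix_i^{p^{m_i}}$ has no non-trivial zero in $F$. The principal part then has none in the residue field of $V'$, which is separable over $F$. Given a non-integral point of $\Abf$, choose $i$ such that $x_i^{p^{m_i}}$ has least valuation, and with $m_i$ maximal subject to this. Dividing the equation by $x_i^{p^{m_i}}$ and reducing produces such a zero. This proves the claim.

The $\Abf$-torsor $\Rbf\backslash\Bbf\to\Sbf\backslash\Bbf$ becomes trivial over the $V'$-point $\Sbf\beta$. By the claim, $\Rbf\beta$ is a $V'$-point, hence a $V$-point. Since $\Rbf$ is split solvable, this point lifts to $\Bbf(V)$. Thus $x=w_1\beta\in w_1\Bbf(V)\subset w\Gbf_1(V)$.
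\end{proof}

We now fix the tuple $\Pcal$ and the matrix $c$ given by Lemma~\ref{lem:inverse} for the conjugation action of $\Gbf$ on matrices and the point $\gamma$. Thus
\begin{equation}\label{eq:equiv}
\Pcal(g^{-1}yg)=c(g)\Pcal(y),
\end{equation}
and $\Pcal$ has no zero on $\Ocal_G(\gamma)$.

\begin{prop}\label{prop:lifts}
There is $R>0$ such that each $y\in\Ocal_G(\gamma)$ can be written as $g^{-1}\gamma g$ with $g\in G$ and $\|g\|\le\rho(y)^R$, where $\rho(y)=q\|y\|\max(1,|\Pcal(y)|^{-1})$.
\end{prop}
\begin{proof}
Otherwise choose $y_n=g_n^{-1}\gamma g_n$ such that $\|hg_n\|>\rho(y_n)^n$ for all $h\in H$. In a non-principal ultrapower, let $V$ consist of the sequences bounded by a fixed power of $\rho(y_n)$. Lemma~\ref{lem:inverse}(2) applies to $g=(g_n)$. Lemma~\ref{lem:torsor} then gives $h\in\Hbf(F^*)$ with $hg\in\GL_N(V)$, a contradiction.
\end{proof}

\section{Main results}\label{sec:main}

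When $G_\gamma$ is unimodular, a choice of Haar measures gives an invariant measure on $G_\gamma\backslash G$. We transport it to a measure $\mu$ on $\Ocal_G(\gamma)$, and put
\[
O_\gamma^G(f)=\int_{G_\gamma\backslash G}f(g^{-1}\gamma g)\frac{dg}{dg_\gamma}=\int f\,d\mu .
\]

\begin{thm}\label{th:main}
Let $\Gbf$ be a connected reductive group over $F$, and let $\gamma\in G$.
\begin{enumerate}
\item The group $G_\gamma$ is unimodular.
\item For each $f\in C_c^\infty(G)$, the integral $O^G_\gamma(f)$ converges absolutely.
\end{enumerate}
\end{thm}

We shall prove (2) in a stronger form. Fix $C_0\ge1$, and put
\[
S_n=\{y\in\Ocal_G(\gamma)\mid \|y\|\le C_0,\ |\Pcal(y)|=q^{-n}\}.
\]

\begin{thm}\label{th:decay}
There is $\alpha>0$ such that $\mu(S_n)\le q^{-\alpha n}$ for all large $n$.
\end{thm}

This implies Theorem~\ref{th:main}(2). Indeed, the $S_n$ cover the part of the class where $\|y\|\le C_0$, they are empty for $n\ll0$, and each has finite measure by Proposition~\ref{prop:lifts}.

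\section{A global volume estimate}\label{sec:global}

In this section only, $\Gbf\subset\SL_N$ is a split connected reductive group over $\FF_p$, of semisimple rank $r$. Fix integers $e$ and $D$.

\begin{defn}
Let $h\ge1$. A \emph{global datum of size at most $h$} consists of:
\begin{itemize}
\item a finite separable extension $k$ of $\FF_p(t)$, with constant field $\FF_q$, and two distinct places $v,\infty$ of degree one;
\item an element $\gamma\in\Gbf(k)$;
\item a tuple $\Pcal$ of length at most $D$ and a matrix $c$, consisting of $\lambda$-polynomials on $\Gbf$ over $k$ of level $e$ and degree at most $D$, and satisfying \eqref{eq:equiv}.
\end{itemize}
We require that $h$ bounds the genus of $k$, and the heights of $t$, of the entries of $\gamma$, and of the coefficients of $\Pcal$ and $c$.

A Borel set $\Bcal\subset\Gbf(k_v)$ is \emph{separated} if every $\delta\in\Gbf(k_v)$ that centralises $\gamma$ and satisfies $\delta\Bcal\cap\Bcal\ne\emptyset$ lies in the first congruence subgroup of $\Gbf(\Oscr_v)$.
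\end{defn}

We give $\Gbf(\Oscr_w)$ volume $1$ at every place $w$.

\begin{prop}\label{prop:global}
There is a constant $C\ge2$, depending only on $(\Gbf,e,D)$, with the following property. Fix $q$, $R>0$ and $0<\eta\le1/C$, and let $n$ be a sufficiently large real number. Take a global datum of size at most $h\le\eta^{r+2}n$, and a separated set $\Bcal$ on which $\|g\|\le q^{Rn}$ and $\|g^{-1}\gamma g\|\le q^h$.
\begin{enumerate}
\item We have $\vol(\Bcal)\le q^{C\eta^2n}$.
\item If $0<|\Pcal(g^{-1}\gamma g)|\le q^{-n}$ on $\Bcal$, then $\vol(\Bcal)\le q^{-\eta^{r+1}n/C}$.
\end{enumerate}
\end{prop}
\begin{proof}
Implied constants depend only on $(\Gbf,e,D)$, unless stated otherwise. Let $\Ade$ be the ring of ad\`eles of $k$, and let $\Kcal=\prod_w\Gbf(\Oscr_w)$. The height of an adelic matrix is the degree of its polar divisor.

\emph{Step 1: unfolding.} Let $\Omega$ be the set of $y\in\Gbf(\Ade)$ with $\|y_v\|\le q^h$ and $\|y_w\|\le\|\gamma\|_w$ for $w\neq v$. In case (2), we also require $0<|\Pcal(y_v)|\le q^{-n}$. An element of $\Gbf(k)\cap\Kcal$ congruent to $1$ at $v$ is trivial. Hence $\Bcal\times\prod_{w\ne v}\Gbf(\Oscr_w)$ injects into $\Gbf(k)_\gamma\backslash\Gbf(\Ade)$, and
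\begin{equation}\label{eq:unfold}
\vol(\Bcal)\le\int_{\Gbf(k)\backslash\Gbf(k)\Bcal\Kcal}N(x)\,dx,\qquad N(x)=\#\{\delta\in\Gbf(k)\mid x^{-1}\delta x\in\Omega\}.
\end{equation}

\emph{Step 2: reduction theory.} Fix a Borel subgroup $\Tbf\Ubf$, and let $2\rho$ be the sum of the positive roots. For $a\in\Tbf(\Ade)$, define the degree $d\in X_*(\Tbf)$ by $|\chi(a)|=q^{\langle\chi,d\rangle}$. By Harder's reduction theory \cite{Har68,Har69}, every point of $\Gbf(k)\backslash\Gbf(\Ade)$ is represented by some $x=ua\kappa\in\Ubf(\Ade)\Tbf(\Ade)\Kcal$ with $\langle\alpha,d\rangle\ge-O(h)$ for each simple root $\alpha$. (Harder's lower bound is linear in the genus.) Both the class number of $k$ and the volume of $\Ubf(k)\backslash\Ubf(\Ade)$ are $q^{O(h)}$. So the points with a given $d$ form a set of measure at most
\begin{equation}\label{eq:siegel}
q^{O(h)-\langle2\rho,d\rangle}.
\end{equation}

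Suppose that $x\in\Gbf(k)\Bcal\Kcal$, and let $w_\chi$ be a highest weight vector of dominant weight $\chi$. The adelic norm of $x^{-1}w_\chi$ is $q^{-\langle\chi,d\rangle}$, and by the product formula it is at least $q^{-O(Rn)}$. Letting $\chi$ run through generators of the monoid of dominant weights, we get $d=O(Rn+h)$. So the number of values of $d$ that occur is polynomial in $n$.

Fix such a $d$. For some $j\in\{1,\dots,r+1\}$, no simple root has $\langle\alpha,d\rangle\in(s,S]$, where
\[s=\eta^{j+1}n,\qquad S=\eta^jn.\]
Note that $h\le s$. Let $\Qbf=\Mbf\Nbf$ be the standard parabolic subgroup for which the simple roots of $\Mbf$ are those with $\langle\alpha,d\rangle\le s$. Choose a central cocharacter $\nu$ of $\Mbf$ with $d-\nu=O(s)$. Then $\langle\alpha,\nu\rangle\ge S-O(s)$ for every root $\alpha$ of $\Nbf$.

Put $a_\infty=\nu(\varpi_\infty^{-1})$, where $\varpi_\infty$ is a uniformiser at $\infty$. By Riemann--Roch we may choose the representative so that $u$ and $aa_\infty^{-1}$ have height $O(s)$. Since $\nu$ is dominant, $a_\infty^{-1}ua_\infty$ also has height $O(s)$. Thus $x=a_\infty x'$ with $x'$ of height $O(s)$.

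\emph{Step 3: counting.} If $\delta$ is counted by $N(x)$, then the poles of $a_\infty^{-1}\delta a_\infty$ are bounded by an effective divisor of degree $O(s)$ that depends only on $x$. Take a highest weight line with stabiliser $\Qbf$. The matrix coefficients of $\delta$ from this line to the other weight spaces vanish at $\infty$ to order at least $S-O(s)$, and they have only $O(s)$ poles. For $\eta$ small they are therefore zero, so $\delta\in\Qbf(k)$.

Write $\delta=lz$ with $l\in\Mbf(k)$ and $z\in\Nbf(k)$. There is an effective divisor $\Delta$ of degree $O(s)$, depending only on $x$, such that the entries of $l$ lie in $H^0(\Delta)$ and the root coordinates of $z$ satisfy
\begin{equation}\label{eq:box}
z_\alpha\in H^0(\Delta+\langle\alpha,\nu\rangle\infty).
\end{equation}
There are $q^{O(s)}$ choices for $l$, and $q^{\langle2\rho,\nu\rangle+O(s)}$ choices for $z$. By \eqref{eq:siegel}, the contribution of $d$ to \eqref{eq:unfold} is at most $q^{O(s)}$. As $s\le\eta^2n$, this proves (1).

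\emph{Step 4: the saving.} In case (2), \eqref{eq:equiv} and Lemma~\ref{lem:lambda} give
\[0<|\Pcal(lz)|_v\le q^{-n+O(s)}.\]
Fix $l$. Each entry of $\Pcal(lz)$ is a polynomial of bounded degree in the $\lambda_e(z_\alpha)$, with coefficients in $k$ of height $O(s)$. If any $z$ occurs, then one of these polynomials, say $f$, is non-zero. Its non-zero coefficients have valuation $O(s)$ at $v$.

Let $b=O(s)$ be the multiplicity of $v$ in $\Delta$, and put $m=\lfloor S/2\rfloor$. By Riemann--Roch, each space \eqref{eq:box} surjects onto $\varpi_v^{-b}\Oscr_v/\varpi_v^m\Oscr_v$. By Lemma~\ref{lem:lambda}, changing the $z_\alpha$ modulo $\varpi_v^m$ changes $f$ by an element of valuation at least $p^{-e}m-O(s)$. So the proportion of $z$ that occur is at most the proportion, for Haar measure, of the points of $(\varpi_v^{-b}\Oscr_v)^{\dim\Nbf}$ at which $\val f\ge p^{-e}m-O(s)$.

The additive map $\lambda_e$ identifies this box with a subgroup of index $q^{O(s)}$ in a box of radius $q^{O(s)}$. Now a polynomial of degree at most $D'$ in $M$ variables, with largest coefficient of absolute value $1$, has valuation at least $i$ on a subset of $\Oscr_v^M$ of measure $O_{q,M,D'}(q^{-i/MD'})$; see \cite[Lemma~2.4]{KT}. Hence the proportion, and with it the contribution of $d$, is at most $q^{C_1s-S/C_1}$ for large $n$, where $C_1=C_1(\Gbf,e,D)$. For $\eta\le1/(2C_1^2)$ this is at most $q^{-S/2C_1}$. Since $S\ge\eta^{r+1}n$, summing over $d$ proves (2).
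\end{proof}

\section{Volumes and bounded derivations}\label{sec:derivations}

Let $Y\subset\Ade^M$ be a smooth affine variety of pure dimension $m$ over a local field $E$, with a nowhere vanishing top form $\omega$. (Here $\Ade^M$ is affine space.) For polynomials $f=(f_1,\dots,f_m)$, let $J_f$ be a polynomial with $df_1\wedge\dots\wedge df_m=J_f\,\omega$ on $Y$. We need an upper and a lower bound for volumes. The first is a standard use of B\'ezout's theorem, in the spirit of \cite{Oes}.

\begin{lem}\label{lem:upper}
The subset of $Y(E)$ where $|f_i|\le r_i$ for all $i$ and $|J_f|\ge r_0$ has $|\omega|$-measure at most $Cr_0^{-1}r_1\cdots r_m$. Here $C$ depends only on $M$ and on the degrees of the $f_i$ and of the equations of $Y$.
\end{lem}
\begin{proof}
Each fibre of $f$ has at most $C$ points with $J_f\ne0$. Now apply the change of variables formula.
\end{proof}

By \emph{defining data} for $(Y,\omega)$ we mean equations for $Y$, together with polynomial identities witnessing two things: that $Y$ is covered by principal open sets on each of which it is cut out by $M-m$ of the equations with an invertible Jacobian minor, and that $\omega$ is a unit times the coordinate volume form on each of them.

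\begin{lem}\label{lem:lower}
Let $\Fcal$ be a finite set of polynomials containing $J_f$, let $\psi\in E[\tau_1,\dots,\tau_m]^M$, and let $\rho\ge2$. Suppose that all coefficients of $\psi$, $f$, $\Fcal$ and the defining data have absolute value at most $\rho$. Suppose also that for every $\tau\in\Oscr_E^m$:
\begin{enumerate}
\item the equations of $Y$ have absolute value at most $\rho^{-C}$ at $\psi(\tau)$;
\item $|\phi(\psi(\tau))|=|\phi(\psi(0))|\ge\rho^{-1}$ for all $\phi\in\Fcal$.
\end{enumerate}
Here $C$ is sufficiently large in terms of $M$ and the degrees of $f$, $\Fcal$ and the defining data, but is independent of $\deg\psi$. Then the set
\[Z=\{z\in Y(E)\mid |\phi(z)|=|\phi(\psi(0))|\text{ for all }\phi\in\Fcal\}\]
has measure at least $c\,|\det d(f\circ\psi)(0)|/|J_f(\psi(0))|$, where $c>0$ depends only on $m$, on $\deg(f\circ\psi)$ and on the size of the residue field.
\end{lem}
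\begin{proof}
Fix $\tau$. By (1) and (2), there is a chart of the defining data in which the system formed by the $M-m$ equations and by $f(z)=f(\psi(\tau))$ has Jacobian at least $\rho^{-O(1)}$ at $\psi(\tau)$. Hensel's lemma gives a solution $z\in Y(E)$ within $\rho^{-C+O(1)}$ of $\psi(\tau)$, and $z\in Z$ if $C$ is large. Hence $f(Z)\supset f\psi(\Oscr_E^m)$.

By B\'ezout's theorem, the measure of $f\psi(\Oscr_E^m)$ is at least a constant times $\int|\det d(f\circ\psi)|\,d\tau$. By the equivalence of norms on polynomials of bounded degree, this integral is at least a constant times $|\det d(f\circ\psi)(0)|$. Finally, the measure of $f(Z)$ is at most $|J_f(\psi(0))|$ times that of $Z$.
\end{proof}

We now construct maps $\psi$. Fix a non-principal ultrafilter on an infinite set of positive integers $n$. For a sequence $x=(x_n)$ in $F$ with $|x_n|\le q^{O(n)}$, put $v(x)=\lim\val(x_n)/n$, the limit being taken along the ultrafilter. These sequences, modulo those with $v(x)=\infty$, form a valued field $L$ with value group $\mathbb R$. A diagonal argument shows that $L$ is spherically complete. It contains $F$ as a trivially valued subfield. By Lemma~\ref{lem:lambda} it is a $t$-field, and $v(dx/dt)\ge v(x)$.

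\begin{defn}
Let $K\subset L$ be a subfield. A derivation $\partial\colon K\to L$ is \emph{bounded} if $v(\partial x)\ge v(x)$ for all $x\in K$.
\end{defn}

\begin{lem}\label{lem:dual}
Let $\mathcal D$ be an $m$-dimensional $L$-space of derivations $K\to L$, and let $\omega$ generate $\bigwedge^m\mathcal D^\vee$. Suppose that
\[v(d\log f_1\wedge\dots\wedge d\log f_m/\omega)\ge\beta\qquad\text{for all }f_1,\dots,f_m\in K^\times.\]
Then for each $\eps>0$ there are bounded $\partial_1,\dots,\partial_m\in\mathcal D$ with $v(\omega(\partial_1,\dots,\partial_m))\le-\beta+\eps$.
\end{lem}
\begin{proof}
The forms $d\log f$ span $\mathcal D^\vee$. Choose $f_1,\dots,f_m$ for which the valuation above is within $\eps/m$ of its infimum. By Cramer's rule, every $d\log f$ is a combination of the $d\log f_i$ with coefficients of valuation at least $-\eps/m$. Multiply the dual basis by an element of valuation $\eps/m$.
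\end{proof}

The following proposition is our replacement for resolution of singularities.

\begin{prop}\label{prop:integrate}
Let $K\subset L$ be a countable subfield containing $t$. Let $\partial_0,\dots,\partial_m$ be bounded derivations with $\partial_0t=1$ and $\partial_it=0$ for $i>0$. For each $\eps>0$ there are $\pi\in L$ with $0<v(\pi)<\eps$, and a homomorphism $\Phi\colon K\to L[[\tau_0,\dots,\tau_m]]$, such that:
\begin{enumerate}
\item $\Phi(t)=t+\pi\tau_0$;
\item $\Phi(x)\equiv x+\pi\sum_i\partial_i(x)\tau_i$ modulo terms of degree at least $2$;
\item for $x\ne0$, the coefficients of degree $j$ in $\Phi(x)/x$ have valuation at least $jv(\pi)/2$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\pi_1\in L$ with $0<v(\pi_1)<\eps/2$ and $v(\pi_1)\notin\mathbb Q\cdot v(K^\times)$. Then $\pi_1$ is transcendental over $K$, and the $\partial_i$ extend to bounded derivations of $K(\pi_1)$ killing $\pi_1$. Let $A$ be the valuation ring of $K(\pi_1)$. The map $x\mapsto x+\sum\partial_i(x)\tau_i$ is a homomorphism $A\to\Oscr_L[\tau]/(\tau)^2$.

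By Gabber--Ramero \cite[Theorem~6.5.8, Corollary~6.5.21]{GR}, the cotangent complex over $\FF_p$ of any valuation ring of characteristic $p$ is a flat module placed in degree $0$. So the obstruction to lifting a homomorphism from $\Oscr_L[\tau]/(\tau)^j$ to $\Oscr_L[\tau]/(\tau)^{j+1}$ lies in a finite direct sum of copies of
\[\Ext^1_A(\Omega_{A/\FF_p},\Oscr_L)=\Ext^1_{\Oscr_L}(\Omega_{A/\FF_p}\otimes_A\Oscr_L,\Oscr_L).\]
This group vanishes: an extension with flat quotient is pure, and the maximal valuation ring $\Oscr_L$ is pure-injective \cite{War}. We thus obtain $\Phi_1\colon A\to\Oscr_L[[\tau]]$, which extends to a homomorphism $K(\pi_1)\to L[[\tau]]$. Taking $\Phi_1(t)-t$ as the new variable $\tau_0$, we may assume that $\Phi_1(t)=t+\tau_0$.

Put $\pi=\pi_1^2$ and $\Phi(x)(\tau)=\Phi_1(x)(\pi\tau)$. Then (1) and (2) hold. If $0\le v(x)\le v(\pi_1)$, then the coefficients of degree $j\ge1$ in $\Phi(x)/x$ have valuation at least $(2j-1)v(\pi_1)$, so (3) holds for $x$. Such elements generate $K(\pi_1)^\times$, and (3) is preserved by products and inverses.
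\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix an isomorphism $\Theta$, defined over $F^s$, from $\Gbf$ to a split group $\Gbf_0$ over $\FF_p$. We shall twice apply Proposition~\ref{prop:model}(1) to a tuple containing the coefficients of $\Theta^{\pm1}$, of $\gamma$, of defining data for $\Gbf$ and $\Hbf$, and of a basis $\xi_1,\dots,\xi_d$ of $\hfr$. The following are first-order properties of this tuple:
\begin{itemize}
\item $\Theta$ is an isomorphism of groups onto $\Gbf_0$;
\item $\Hbf$ is a smooth subgroup, and the $\xi_i$ form a basis of its Lie algebra;
\item $\Hbf$ has the same separable points as the centraliser of $\gamma$.
\end{itemize}
We always preserve these properties. We keep the same notation for the new objects, which are defined over a finite separable extension $k$ of $\FF_p(t)$. Thus $\Hbf(E)$ is the centraliser of $\gamma$ in $\Gbf(E)$ for every $t$-field $E\supset k$. We use $\Theta$ to apply Proposition~\ref{prop:global}, and we write $H_1$ for the intersection of $\Hbf(E)$ with the first congruence subgroup of $\Gbf_0(\Oscr_E)$ when $E$ is local.

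\begin{proof}[Proof of Theorem~\ref{th:main}(1)]
The modulus character of $H$ is $|\chi|^{\pm1}$, where $\chi=\det(\Ad\mid\hfr)$. Suppose that $|\chi(h)|\ne1$ for some $h\in H$. Then $\chi(h)=w^{p^j}$ for some $j$ and some $w$ which is not a $p$-th power in $F^s$. Add $h$ and $w$ to the tuple, and transfer these properties as well. We obtain $h\in\Hbf(k)$ with $\chi(h)$ non-constant. After extending the constants, $k$ has two places $v,\infty$ of degree one, with $|\chi(h)|_v\ne1$. Put $E=k_v$.

Let $\Sigma\subset\Gbf(E)$ be a compact analytic slice through $1$ for the action of $\Hbf(E)$, so that $\Hbf(E)\times\Sigma\to\Gbf(E)$ is an open embedding. The Haar measure of $\Gbf(E)$ pulls back to the product of a left Haar measure and a measure on $\Sigma$. The set $\Bcal_n=H_1h^n\Sigma$ is separated, and its volume is a constant times the left Haar measure of $h^{-n}H_1h^n$. After replacing $h$ by $h^{-1}$ if necessary, this volume grows exponentially in $n$.

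On $\Bcal_n$ we have $\|g\|\le q^{O(n)}$, while $g^{-1}\gamma g$ remains bounded. This contradicts Proposition~\ref{prop:global}(1), with $\Pcal=1$ and $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
Let $e$ be the level of $\Pcal$ and $c$, and let $D$ bound their size and degrees after transport by $\Theta$. Let $C$ be the constant of Proposition~\ref{prop:global} for $(\Gbf_0,e,D)$, and put
\[\eta=1/C,\qquad\delta=\eta^{r+1}/C,\qquad\alpha=\delta/10.\]
Suppose that $\mu(S_n)>q^{-\alpha n}$ for infinitely many $n$.

\smallskip
\emph{Step 1: a typical point.} By Proposition~\ref{prop:lifts}, there is $R'$ such that for $n\ge1$ the set
\[\Bcal_n=\{g\in G\mid \|g\|\le q^{R'n},\ g^{-1}\gamma g\in S_n\}\]
maps onto $S_n$. For $g\in\Bcal_n$, let $m_n(g)$ be the Haar measure of $\{h\in H\mid hg\in\Bcal_n\}$. It depends only on $Hg$. It is bounded below, since $\Bcal_n$ is stable under $H\cap\SL_N(\Oscr)$, and it is at most $q^{O(n)}$ by Lemma~\ref{lem:upper}.

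We have $\mu(S_n)=\int_{\Bcal_n}m_n(g)^{-1}dg$. Sort the points by the size of $m_n$ and pass to a subsequence. This gives a real number $b\ge0$ and subsets $\Bcal_n'\subset\Bcal_n$ with
\begin{equation}\label{eq:fibre}
m_n(g)=q^{bn+o(n)}\text{ uniformly on }\Bcal'_n,\qquad \vol(\Bcal_n')\ge q^{(b-\alpha)n-o(n)}.
\end{equation}

Let $K_0\subset F$ be a countable $t$-field over which $\Gbf,\Hbf,\gamma,\Pcal,c$ and the $\xi_i$ are defined. Fix an invariant top form over $K_0$ on each $\Gbf^{[e']}$. Each of these forms defines a Haar measure on $G$. Let $f=(f_1,\dots,f_m)$ be polynomials over $K_0$ on $\Gbf^{[e']}$, where $m=\dim\Gbf^{[e']}$, and let $\rho_0,\dots,\rho_m$ be rational numbers with $\rho_0-\sum_{i>0}\rho_i<b-\alpha$. By Lemma~\ref{lem:upper}, the set where $|f_i|\le q^{-\rho_in}$ for all $i>0$ and $|J_f|\ge q^{-\rho_0n}$ has volume $o(\vol\Bcal_n')$. There are countably many such conditions. So we can choose $g_n\in\Bcal'_n$ avoiding each of these sets for all large $n$.

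Form $L$ using our subsequence. Let $g=(g_n)\in\Gbf(L)$ and $y=g^{-1}\gamma g$. The entries of $y$ have $v\ge0$, and the least valuation of an entry of $\Pcal(y)$ is $1$. For all $e'$ and $f$ as above,
\begin{equation}\label{eq:typical}
J_f(g)\ne0\quad\Longrightarrow\quad v(J_f(g))-\sum_iv(f_i(g))\ge b-\alpha .
\end{equation}

It follows that $\lambda_{e'}(g)$ is a generic point of $\Gbf^{[e']}$ over $K_0$, for every $e'$. Indeed, its Zariski closure is generically smooth, since $L/K_0$ is separable. If the closure were proper, some $f_1$ would vanish at $g$ with $df_1(g)\ne0$, contrary to \eqref{eq:typical}.

\smallskip
\emph{Step 2: an algebraic bound for the fibres.} Consider $d$-tuples $\phi$ of polynomials over $K_0$ in the entries of $g$ and of $\lambda_{e'}(y)$, for varying $e'$. Put $J_\phi=\det(\xi_i\phi_j)$, where $\xi_i$ differentiates along left translation of $g$ and $y$ is held fixed. We claim that, for some $\phi$, the values of $J_\phi$ and of the $\phi_j$ at $g$ are non-zero and
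\begin{equation}\label{eq:certificate}
v(J_\phi)-\sum_jv(\phi_j)\le b+\alpha .
\end{equation}
This is clear if $d=0$, so let $d>0$.

Let $K_1\subset L$ be the $t$-field generated by $K_0$ and all the $\lambda_{e'}(y)$, and put $K=K_1(g)$. A polynomial over $K_0$ in $g$ and $\lambda_{e'}(y)$ is a $\lambda$-polynomial in $g$. If it vanishes at $g$, then by genericity it vanishes identically, and in particular on $\Hbf(L)g$. As $y$ is constant on this coset, $\hfr\otimes L$ acts by $K_1$-derivations $K\to L$.

Suppose that the claim fails. The hypothesis of Lemma~\ref{lem:dual} need only be checked on polynomials, so it holds with $\beta=b+\alpha$. We obtain bounded $\partial_1,\dots,\partial_d\in\hfr\otimes L$ whose determinant in the basis $(\xi_i)$ has valuation at most $-b-3\alpha/4$. Apply Proposition~\ref{prop:integrate} with $\partial_0=d/dt$ and $d\cdot v(\pi)<\alpha/4$, and then set $\tau_0=0$. By \eqref{eq:taylor}, $\Phi$ fixes $K_1$. So $\Phi(g)g^{-1}$ centralises $\gamma$. It lies in $\Hbf(L[[\tau]])$, because the fraction field of $L[[\tau]]$ is separable over $F$.

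Truncate $\Phi(g)$ in a large fixed degree, and represent its coefficients by sequences in $F$, using $g_n$ for the constant term. Multiplying by $g_n^{-1}$ gives polynomial maps $\psi_n$. Choose any $\phi$ with $J_\phi(g)\ne0$. We apply Lemma~\ref{lem:lower} to $Y=\Hbf$ and $\psi_n$, with
\[f(h)=\phi(hg_n,\lambda_{e'}(g_n^{-1}\gamma g_n)),\]
and with $\Fcal$ consisting of $J_f$ and of those entries of $hg_n$ whose index is that of a non-zero entry of $g$. The remaining entries vanish identically on $\Gbf$.

By Proposition~\ref{prop:integrate}(3), we may take $\rho=q^{M_0n}$ with $M_0$ independent of the degree of truncation, while the valuation of the truncation error tends to infinity with that degree. So the hypotheses of the lemma hold for a set of $n$ in the ultrafilter. Every $h\in Z$ satisfies $\|hg_n\|=\|g_n\|$, and hence $hg_n\in\Bcal_n$. The lemma gives $m_n(g_n)\ge q^{(b+\alpha/2)n-o(n)}$, which contradicts \eqref{eq:fibre}. This proves the claim.

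\smallskip
\emph{Step 3: a polydisc.} Fix $\phi$ satisfying \eqref{eq:certificate}, of some level $e'\ge e$. Put $Y=\Gbf^{[e']}$ and $m=\dim Y$, and let $\omega$ be the chosen form on $Y$. Let $f$ be a set of $m$ affine coordinates with $J_f(g)\ne0$. Let $\Fcal$ consist of the following polynomials on $Y$: $J_f$, $J_\phi$, the $\phi_j$, and those entries of $g$, $y$ and $\Pcal(y)$ that are not identically zero.

Let $\eps>0$. It will be chosen small in terms of $e'$, $m$, $\alpha$ and $\eta$ only. Apply Lemma~\ref{lem:dual} to the $K_0$-derivations of $K_0(\lambda_{e'}(g))$, with $\beta=b-\alpha$, as permitted by \eqref{eq:typical}. Then apply Proposition~\ref{prop:integrate} with $\partial_0=d/dt$. Put $\theta=v(\pi)<\eps$, and let $\psi\in L[\tau_0,\dots,\tau_m]^M$ be the truncation of $\Phi(\lambda_{e'}(g))$ in degree $N_1$.

For a polynomial $\varphi$ over $K_0$, let $\varphi^\sharp$ be obtained by replacing each coefficient $a$ by $\sum_{i\le N_1}D_i(a)(\pi\tau_0)^i$. By \eqref{eq:taylor}, $\varphi^\sharp(\psi)$ approximates $\Phi(\varphi(g))$, with an error whose valuation tends to infinity with $N_1$. Hence there is $M_0>0$ such that, for any given $M_1$, the following hold for all large $N_1$.
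\begin{enumerate}
\item[(a)] The coefficients of $\psi$ have $v\ge-M_0$, and $v(\varphi(\psi(0)))\le M_0$ for $\varphi\in\Fcal$.
\item[(b)] If $\varphi$ is an equation of $Y$, then all coefficients of $\varphi^\sharp(\psi)$ have $v\ge M_1$.
\item[(c)] If $\varphi\in\Fcal$, then the non-constant coefficients of $\varphi^\sharp(\psi)$ have larger valuation than its constant term $\varphi(\psi(0))$.
\item[(d)] At $\psi(0)$, the entries of $y$ have $v\ge0$, those of $\Pcal(y)$ have $v\ge3/4$, and $v(J_\phi)-\sum_jv(\phi_j)\le b+2\alpha$.
\item[(e)] With $j(\tau_0)=\det\bigl(\partial(f\circ\psi)/\partial\tau_i\bigr)_{1\le i\le m}(\tau_0,0,\dots,0)$, we have
\[v(j(0))-v(J_f(\psi(0)))\le-(b-\alpha)+(m+2)\eps.\]
\end{enumerate}
We fix $M_1$ large enough, compared with $M_0$ and the degrees of $\Fcal$ and the defining data, for Lemma~\ref{lem:lower} to apply below. We then fix $N_1$ so that (a)--(e) hold and $N_1\theta\ge2M_1$. We have left room in these inequalities, so we may assume that all the constants in them are rational multiples of $\theta$.

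\smallskip
\emph{Step 4: specialisation.} Let $a$ be the tuple of coefficients of the equations of $Y$ and of the members of $\Fcal$. The existence of $\pi$ and $\psi$ satisfying $v(\pi)>0$ and (a)--(e) is a formula in the language of valued fields, with parameters $(D_i(a))_{i\le N_1}$. It holds in an algebraic closure of $L$, where these parameters lie in a trivially valued subfield. By Proposition~\ref{prop:model}(2), its truth for trivially valued parameters depends only on which of finitely many polynomials over $\FF_p$ vanish at them. This is a first-order condition on $a$ in $F^s$.

Add to the tuple described at the start of this section the tuple $a$, and the coefficients of $\Pcal,c,\phi,\omega$ and of defining data for $Y$. Apply Proposition~\ref{prop:model}(1), preserving the condition just found and all the identities that relate these objects. In particular, $Y$ is still the prolongation of $\Gbf$, and \eqref{eq:equiv} still holds. Degrees do not increase, so $C$, $\eta$ and $\delta$ remain valid. All the objects are now defined over a global field $k$.

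The formula holds in an algebraic closure of $\overline k((z))$, with its $z$-adic valuation. A solution lies in a finite extension of $\overline k((z))$, and we may rename that extension $\overline k((z))$. Conditions (a)--(e) are open, so we may take $\pi$ and the coefficients of $\psi$ to be Laurent polynomials in $z$. After a finite separable extension of $k$, their coefficients lie in $k^{1/Q}$ for some power $Q>1$ of $p$. Normalise the valuation so that $v(\pi)=\theta$ again, and put $\zeta=v(z)$.

After extending the constants, we may assume that $k$ has two places $\mathfrak p,\infty$ of degree one, that the transferred tuple has no pole at $\mathfrak p$, and that $\varpi=t-t_0$ is a uniformiser at $\mathfrak p$ for some constant $t_0$. From now on $\FF_q$ is the constant field of $k$. The symbol $O(1)$ may depend on everything chosen so far.

\smallskip
\emph{Step 5: a family of global fields.} Put $E=\FF_q((u))$. Let $\iota_0\colon k^{1/Q}\to E$ be the completion at $\mathfrak p$, with $\varpi^{1/Q}\mapsto u$. For a large integer $\ell$, put $n=\ell/\zeta$, and specialise our Laurent polynomials by $\iota_0$ and $z\mapsto u^\ell$. Each of the finitely many non-zero Laurent polynomials $x$ that occur then has valuation $nv(x)+O(1)$.

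The embedding $\iota_0$ makes $t$ a $p$-th power, so we must perturb it. This is the purpose of the variable $\tau_0$. For a large multiple $s$ of the class number of $k$, choose $\vartheta\in k$ with divisor $s(\mathfrak p-\infty)$. Define
\[k'=k(u),\qquad u^Q-\vartheta^{Q-1}u=\varpi .\]
This equation is separable, and it is Eisenstein at $\mathfrak p$. So $k'$ has a place of degree one above $\mathfrak p$, with completion $E$ and different exponent $Q(Q-1)s$.

Dividing by $\vartheta^Q$ gives $(u/\vartheta)^Q-u/\vartheta=\varpi\vartheta^{-Q}$. Hence there is a place of degree one above $\infty$ for $s$ large. Moreover, any other ramification lies above the remaining poles of $\varpi$, where the different is bounded independently of $s$. By the Hurwitz formula,
\begin{equation}\label{eq:genus}
\operatorname{genus}(k')\le Q(Q-1)s+O(1).
\end{equation}

Let $\iota_1\colon k\to k'\to E$ be the new embedding. It makes $E$ a $t$-field. We have $\iota_1(\varpi)=\iota_0(\varpi)+\sigma$, where $\sigma=-\iota_1(\vartheta)^{Q-1}u$. Differentiating the equation of $u$ gives
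\[c(E)=\val(dt/du)=Q(Q-1)s=\val\sigma-1.\]
Taylor's formula gives $\iota_1(x)=\sum_i\iota_0(D_ix)\sigma^i$ for $x\in k$ integral at $\mathfrak p$.

Choose $s$ so that $\val\pi\le\val\sigma\le2\theta n$, and so that $\tau_0=\sigma/\pi$ does not have the same valuation as any root of the specialised polynomial $j$. This is possible for large $n$, since $j$ has bounded degree. Then $\tau_0\in\Oscr_E$ and $|j(\tau_0)|\ge|j(0)|$. At this value of $\tau_0$, the coefficients of $\varphi^\sharp$ agree with those of $\iota_1(\varphi)$ up to valuation $2M_1n-O(1)$.

\smallskip
\emph{Step 6: the contradiction.} View all groups and varieties over $E$ by means of $\iota_1$. By (a)--(c), Lemma~\ref{lem:lower} applies to $\psi(\tau_0,\cdot)$ with $\rho=q^{M_0n+O(1)}$. By (e), it gives an open set $Z\subset Y(E)=\Gbf(E)$ of $|\omega|$-measure at least $q^{(b-\alpha-(m+2)\eps)n-O(1)}$. On $Z$, each $\varphi\in\Fcal$ has the same absolute value as at $\psi(0)$.

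We compare $|\omega|$ with the Haar measure that gives $\Gbf_0(\Oscr_E)$ volume $1$. A ball of fixed small radius about the identity in $Y(E)$ has $|\omega|$-measure $O(1)$. By Lemma~\ref{lem:lambda}, it contains a congruence subgroup of level at most $p^{e'}C_{e'}c(E)+O(1)$. Since $c(E)\le2\eps n$, we obtain
\[\vol(Z)\ge q^{(b-\alpha-C'\eps)n-O(1)},\]
where $C'$ depends only on $p$, $e'$ and $m$. We take $\eps$ so small that $C'\eps\le\alpha$ and $8\eps\le\eta^{r+2}$.

Along a coset $\Hbf(E)g$, the element $y=g^{-1}\gamma g$ is constant, and hence so is $\lambda_{e'}(y)$. Apply Lemma~\ref{lem:upper} on $\Hbf$ to the functions $\phi_j$, using (d). It shows that for every $g\in Z$ the set $\{h\in\Hbf(E)\mid hg\in Z\}$ has measure at most $q^{(b+2\alpha)n+O(1)}$, for the invariant form dual to the $\xi_i$. By Theorem~\ref{th:main}(1), applied over $E$, the group $\Hbf(E)$ is unimodular. So the image of $Z$ in $\Hbf(E)\backslash\Gbf(E)$ has invariant measure at least $q^{-4\alpha n-O(1)}$.

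Choose a Borel section $\Sigma\subset Z$ of this image, and put $\Bcal=H_1\Sigma$. This set is separated. The measure of $H_1$ is bounded below independently of $n$, by Hensel's lemma, since $\Hbf$ is a fixed smooth $k$-group and $[E:k_{\mathfrak p}]=Q$. Therefore
\begin{equation}\label{eq:large}
\vol(\Bcal)\ge q^{-4\alpha n-O(1)}.
\end{equation}

On the other hand, (a) and (d) show that for large $n$ we have, on $\Bcal$,
\[\|g\|\le q^{O(n)},\qquad\|g^{-1}\gamma g\|\le q^{O(1)},\qquad0<|\Pcal(g^{-1}\gamma g)|\le q^{-n/2}.\]
Since $[k':k]=Q$ is fixed, the heights in $k'$ of $t$, of $\gamma$, and of the coefficients of $\Pcal$ and $c$ are $O(1)$. By \eqref{eq:genus}, the genus of $k'$ is at most $2\eps n+O(1)$. So for large $n$ we have a global datum of size at most $\eta^{r+2}n/2$. Proposition~\ref{prop:global}(2), applied with $n/2$ in place of $n$, gives
\[\vol(\Bcal)\le q^{-\delta n/2}=q^{-5\alpha n}.\]
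This contradicts \eqref{eq:large} as $n\to\infty$. Theorem~\ref{th:decay} follows, and with it Theorem~\ref{th:main}.
\end{proof}

\begin{thebibliography}{DKV84}
\bibitem[Bor91]{Bor} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem[B\v CS25]{BCS} A.~Bouthier, K.~\v Cesnavi\v cius and F.~Scavia, \emph{Generically trivial torsors under constant groups}, arXiv:2505.00505.
\bibitem[CL16]{CL} P.-H.~Chaudouard and G.~Laumon, \emph{Sur le comptage des fibr\'es de Hitchin nilpotents}, J. Inst. Math. Jussieu \textbf{15} (2016).
\bibitem[CGP15]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
\bibitem[DKV84]{DKV} P.~Deligne, D.~Kazhdan and M.-F.~Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[Del88]{Del} F.~Delon, \emph{Id\'eaux et types sur les corps s\'eparablement clos}, M\'em. Soc. Math. France \textbf{33} (1988).
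\bibitem[Ers67]{Ers} Yu.~L.~Ershov, \emph{Fields with a solvable theory}, Soviet Math. Dokl. \textbf{8} (1967).
\bibitem[FL16]{FL} T.~Finis and E.~Lapid, \emph{On the continuity of the geometric side of the trace formula}, Acta Math. Vietnam. \textbf{41} (2016).
\bibitem[FG21]{FG} M.~Florence and P.~Gille, \emph{Residues on affine Grassmannians}, J. Reine Angew. Math. \textbf{776} (2021).
\bibitem[GR03]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem[GH25]{GH} I.~Glazer and Y.~I.~Hendel, \emph{A lower bound on the analytic log-canonical threshold over local fields of positive characteristic}, arXiv:2511.01270.
\bibitem[Har68]{Har68} G.~Harder, \emph{Halbeinfache Gruppenschemata \"uber vollst\"andigen Kurven}, Invent. Math. \textbf{6} (1968).
\bibitem[Har69]{Har69} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969).
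\bibitem[How74]{Howe} R.~Howe, \emph{The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974).
\bibitem[KP26]{KP} W.~Kim and M.~Park, \emph{Convergence of orbital integrals on unitary groups in positive characteristic}, arXiv:2605.10053.
\bibitem[KT07]{KT} D.~Kleinbock and G.~Tomanov, \emph{Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv. \textbf{82} (2007).
\bibitem[Lau96]{Lau} G.~Laumon, \emph{Cohomology of Drinfeld modular varieties, Part I}, Cambridge Univ. Press, 1996.
\bibitem[Lem22]{Lem} B.~Lemaire, \emph{Une mesure de Radon invariante sur les $F$-strates unipotentes}, arXiv:2212.07247.
\bibitem[McN04]{McN} G.~J.~McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004).
\bibitem[Oes82]{Oes} J.~Oesterl\'e, \emph{R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\mathbb Z_p^N$}, Invent. Math. \textbf{66} (1982).
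\bibitem[Rao72]{Rao} R.~Ranga~Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. \textbf{96} (1972).
\bibitem[Rob56]{Rob} A.~Robinson, \emph{Complete theories}, North-Holland, 1956.
\bibitem[Tem14]{Tem} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, arXiv:1410.3079.
\bibitem[War69]{War} R.~B.~Warfield, Jr., \emph{Purity and algebraic compactness for modules}, Pacific J. Math. \textbf{28} (1969).
\end{thebibliography}
\end{document}
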